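\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Cycles of rational maps with multiplier $|\lambda|\le R$]
{Periodic orbits of rational maps: cycles with multiplier $|\lambda|\le R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the Fatou--Shishikura theorem that also counts
repelling cycles. A rational map of degree $d$ has at most $CdR^9\log 2n$ cycles
of period at most $n$ and multiplier $|\lambda|\le R$, where $R\ge2$ and $C$ is
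an absolute constant. Nothing is assumed about the map, and the factors $d$ and
$\log 2n$ are both necessary. For a single period we obtain the bound
$CdR^2\log^2R$, in which the exponent $2$ is optimal. As consequences, for a set
of periods $n$ of density one all cycles have $|\lambda|>n^{1/10}$, and
partition functions over periodic orbits exceed $e^{nP}$ by at most a polynomial
factor.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Thermodynamic formalism assigns to a map $f$ and a potential $\psi$ the
\emph{pressure}
\[
P(\psi):=\sup_\mu\Big\{h_\mu(f)+\int\psi\,d\mu\Big\},
\]
where $\mu$ runs over the invariant probability measures. For hyperbolic systems
the pressure can also be read off from periodic orbits \cite{Bowen}. It is the
growth rate of the \emph{partition functions}
\[
Z_n(\psi):=\sum_{f^n(p)=p}e^{\psi_n(p)},\qquad
\psi_n:=\sum_{j=0}^{n-1}\psi\circ f^j .
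\]
Without hyperbolicity, this comparison depends on the cycles that expand weakly
or not at all. Bruin and Todd \cite[Section 7]{BT} carry it out for smooth
interval maps under the bounded range condition
$\sup\psi-\inf\psi<h_{top}(f)$, and use it to study recurrence of potentials.
Their maps have only repelling cycles, so a branch of $f^n$ has at most one
fixed point. On the interval this assumption costs little. By \cite{MMS}, for a
$C^2$ map with non-flat critical points, the multipliers of all sufficiently
long cycles are at least $1+\rho$ in modulus, for some $\rho>0$.

This paper is about rational maps $f$ of degree $d\ge2$, whose equilibrium
states were constructed by Denker and Urba\'nski \cite{DU}. Here long cycles can
have multipliers arbitrarily close to $1$, and a single inverse branch of $f^n$
can have many fixed points. We ask how many cycles can have a small multiplier.
Throughout, \emph{period} means minimal period, $\lambda=(f^m)'(p)$ is the
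\emph{multiplier} of a cycle of period $m$ through $p$, and $J$ is the Julia
set. The measures and periodic points in $P(\psi)$ and $Z_n(\psi)$ are taken in
$J$. Sections~\ref{subsec:FS} and \ref{subsec:bunch} recall two kinds of earlier
results, and Section~\ref{subsec:main} states ours.

\subsection{Non-repelling Cycles}\label{subsec:FS}

Fatou showed that there are at most $2d-2$ attracting cycles and finitely many
indifferent ones, see \cite{Milnor}. The sharp bound is from \cite{Shi}.

\begin{theorem}[Fatou, Shishikura]\label{thm:FS}
A rational map of degree $d\ge2$ has at most $2d-2$ cycles with $|\lambda|\le1$.
\end{theorem}

Epstein \cite{Eps} refined this using quadratic differentials. These results do
not restrict the cycles with, say, $|\lambda|\le2$. There can be infinitely many
of those, as for the Feigenbaum polynomial, and the obvious bound for the number
with period at most $n$ is exponential in $n$.

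\subsection{Bunches of Periodic Orbits}\label{subsec:bunch}

Cycles with small multipliers are the obstacle to estimating $Z_n$, because they
may follow one another closely for a whole period. The next result is
\cite[Lemma 7]{BMS}.

\begin{theorem}[Binder, Makarov and Smirnov]\label{thm:BMS}
Let $f$ be a polynomial all of whose cycles in $J$ are repelling. For each
$\eps>0$ there is $r>0$ such that, for large $n$, a set of points of period $n$
in $J$ whose orbits stay within $r$ of each other has at most $e^{\eps n}$
elements.
\end{theorem}

A weaker property serves as a hypothesis in \cite{PRS}. It was verified in
\cite{Prz25} for quadratic polynomials, with indifferent cycles allowed.

\begin{theorem}[Przytycki]\label{thm:Prz}
Let $f$ be a quadratic polynomial, $\eps>0$ and $n$ large. A set of points of
period $n$ in $J$ whose orbits stay within $e^{-\eps n}$ of each other has at
most $e^{\eps n}$ elements. At most one cycle of period $n$ lies within
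$e^{-\eps n}$ of a Cremer fixed point.
\end{theorem}

Both proofs use external rays, so they apply only to polynomials. They treat one
map and one period at a time. A related difficulty arises in \cite{BD}, where
weighted equidistribution is proved under a bounded range condition for a
suitable subset of the periodic points. The authors point out that they have no
a priori bound for the total weight of all the repelling ones.

\subsection{Main Results}\label{subsec:main}

Our main theorem says that, up to a constant depending only on $R$, the bound of
Theorem~\ref{thm:FS} holds for $|\lambda|\le R$ in every dyadic range of
periods.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $f$ be any
rational map of degree $d\ge2$, and let $n\ge1$ and $R\ge2$. Then $f$ has at most
\[
C\,d\,R^9
\]
cycles with period in $(n/2,n]$ and $|\lambda|\le R$. Consequently it has at
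most $2C\,d\,R^9\log 2n$ cycles with period at most $n$ and $|\lambda|\le R$.
\end{theorem}

The bound is uniform over the whole non-compact moduli space. The factors $d$
and $\log 2n$ cannot be improved, see Section~\ref{sec:examples}. Since $R$ may
depend on $n$, every rational map has some expansion on its periodic orbits.

\begin{corollary}\label{cor:most}
For any rational map of degree $d\ge2$, and for all but $O(d\,n^{9/10})$ of the
integers $m\le n$, every cycle of period $m$ has $|\lambda|>m^{1/10}$. The
implied constant is absolute.
\end{corollary}

The next corollary should be compared with the second part of
Theorem~\ref{thm:Prz}.

\begin{corollary}\label{cor:small}
Let $z_0$ be an indifferent fixed point of a rational map $f$ of degree at least
$2$. Call a cycle of period $m$ \emph{small} if it lies within distance $1/m$ of
$z_0$. Then there are at most $C(f)\log 2n$ small cycles of period at most $n$.
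\end{corollary}

For one period at a time we obtain the optimal power of $R$.

\begin{theorem}\label{thm:single}
There is an absolute constant $C$ such that, for all $n\ge1$ and $R\ge2$, a
rational map of degree $d\ge2$ has at most $C\,d\,R^2\log^2R$ cycles with period
$n$ and $|\lambda|\le R$.
\end{theorem}

\begin{remark}
The exponent $9$ in Theorem~\ref{thm:main} is what our proof gives. It cannot be
taken below $2$. We do not know whether every exponent greater than $2$ works.
\end{remark}

Finally we return to partition functions. Here $|f'|$ is the spherical
derivative.

\begin{theorem}\label{thm:Z}
Let $f$ be a rational map of degree at least $2$, let $\phi:J\to\R$ be
$\alpha$-H\"older, and let $t\in\R$. Put $\psi=\phi-t\log|f'|$. There is
$C=C(f,\phi,t)$ such that
\[
Z_n(\psi)\le C\,n^{2+2/\alpha}\,e^{nP(\psi)}\qquad\text{for all }n\ge1 .
\]
If $\phi$ is constant, then $n^{2+2/\alpha}$ can be replaced by $n^2$.
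\end{theorem}

No condition on the range of $\phi$ is needed. The papers \cite{BMS,PRS,Prz25}
concern the exponential growth rate of $Z_n$. The point of Theorem~\ref{thm:Z}
is that the loss is only polynomial.

The idea of the proof of Theorem~\ref{thm:main} is as follows. The first $n$
iterates of $f$ have $O(dn)$ critical values, so the complement of these values
has hyperbolic area $O(dn)$. We show that each cycle of period about $n$ with
bounded multiplier uses up an area of order $n$. Green's formula counts the fixed
points of $f^m$ as a flux through the edge of the region where $f^m$ is close to
the identity, and on that edge Koebe's theorem applies. This step is in the
spirit of the bounds of Hwang and To \cite{HT} for intersections with a diagonal
in terms of volume.

To prevent different periods from using the same area, we measure $f^m(z)-z$
against the closest earlier return of $z$, as one does for circle maps. The
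resulting quotient varies slowly because the iterates of $f$ commute, an
argument reminiscent of the Margulis lemma. Long annuli carry little hyperbolic
area and are treated separately. Our description of them follows Beardon and
Pommerenke \cite{BP}.

Section~\ref{sec:returns} sets up near returns and the decomposition of the
plane, and Section~\ref{sec:annuli} contains the estimates in long annuli.
Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:main},
and Theorem~\ref{thm:single} in Section~\ref{sec:single}.
Section~\ref{sec:examples} gives examples showing which parts of the bounds are
necessary. Theorem~\ref{thm:Z} is proved in Section~\ref{sec:Z}.

\section{Near Returns}\label{sec:returns}

\subsection{Normalisations}\label{subsec:norm}

In Sections~\ref{sec:returns}--\ref{sec:single}, $a\lesssim b$ means $a\le Cb$
for an absolute constant $C$. Derivatives, the discs $D(z,r)$ and the area $dA$
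are Euclidean. We use Koebe's theorems in the following form. If $g$ is
univalent on $D(a,r)$, then its image contains $D(g(a),r|g'(a)|/4)$, and the
values of $|g'|$ at two points of $D(a,r/2)$ differ by a factor at most $81$.

Maps all of whose critical orbits are infinite are dense among the rational maps
of degree $d$. Indeed, for $i<j$, the maps having a critical point $c$ with
$f^i(c)=f^j(c)$ form an algebraic subset of the connected parameter space. This
subset is proper. For large $|b|$, the critical orbits of $z^{-d}+b$ pass through
$b$, and this map is an injective contraction of $D(b,1)$ that does not fix $b$.

By Rouch\'e's theorem, near each cycle of $f$ every nearby map has a cycle with
the same period and a nearby multiplier. Only finitely many cycles have period at
most $n$. So in Theorems~\ref{thm:main} and \ref{thm:single} we may replace $R$
by $2R$ and assume that all critical orbits are infinite. After a M\"obius
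conjugacy we may also assume that $\infty$ has an infinite orbit and does not lie
on a critical orbit.

Fix $n$ and put
\begin{align*}
S&:=\{f^j(c): c\in\Crit(f)\cup\{\infty\},\ 1\le j\le n\},\\
S'&:=\{f^j(c): c\in\Crit(f)\cup\{\infty\},\ 1\le j\le 2n\}.
\end{align*}
These are subsets of $\C$ containing no periodic points, and
$2\le\#S\le\#S'\le4dn$. Let
\[
\delta(z):=\dist(z,S).
\]
For $k\le n$, the set $S$ contains $f^k(\infty)$ and the critical values of
$f^k$. Hence every inverse branch of $f^k$ on $D(z,\delta(z))$ is a univalent
function with values in $\C$.

\subsection{The Sets $W_k$}

For $1\le k\le n$ define
\[
G_k(z):=f^k(z)-z,\qquad W_k:=\{z\in\C\setminus S:\ |G_k(z)|<\delta(z)/10\}.
\]
All fixed points of $f^k$ lie in $W_k$.

\begin{lemma}\label{lem:W}
\begin{itemize}
\item[(a)] The closure of $W_k$ is a compact subset of $\C\setminus S$.
\item[(b)] There is an absolute constant $K\ge1$ such that
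$\sup|(f^k)'|\le K\inf|(f^k)'|$ on each component of $W_k$.
\item[(c)] Let $z\in W_k$, $\Lambda\ge1$ and $|(f^k)'(z)|\le\Lambda$. Then on
$D(z,\delta(z)/(10\Lambda))$ the map $f^k$ is holomorphic, with
$|(f^k)'|\lesssim\Lambda$ and $|(f^k)''|\lesssim\Lambda^2/\delta(z)$.
\item[(d)] If $f^k(p)=p$ and $|(f^k)'(p)|\ge1000$, then $p$ is the only fixed
point of $f^k$ in its component of $W_k$.
\end{itemize}
\end{lemma}

\begin{proof}
The ratio $|G_k|/\delta$ tends to $\infty$ at the points of $S$ and to $1$ at
$\infty$. This gives (a).

Take $z\in W_k$ and write $F=f^k$, $\delta=\delta(z)$ and $\mu=|F'(z)|$. Let $g$
be the inverse branch of $F$ on $D(z,\delta)$ with $g(F(z))=z$. If
$\mu\le\Lambda$, then the image of $g$ contains $D(z,\delta/(5\Lambda))$. So $F$
maps this disc into $D(z,\delta)$, and (c) follows from Cauchy's estimates.

Let $B=D(z,\delta/2)$. On $g(B)$ the modulus of $F'$ varies by a factor at most
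$81$. To prove (b) with $K=10^6$, it therefore suffices to show that the
component of $W_k$ through $z$ lies in $g(B)$ whenever $\mu\ge1000$ or
$\mu\le1/1000$.

If $\mu\ge1000$, then $|g'|\le0.081$ on $B$, so $g(B)\subset D(z,\delta/10)$. For
$y\in\partial g(B)$ we get $|G_k(y)|\ge0.4\delta>\delta(y)/10$, as required. In
this case $g$ is a contraction of $B$, which also proves (d).

If $\mu\le1/1000$, then $g(B)\supset D(z,\delta)$ and $|F'|\le0.081$ there. For
$y\in\partial B$ we get $|F(y)-z|\le\delta/5$, and so
$|G_k(y)|\ge0.3\delta>\delta(y)/10$. The component thus lies in
$B\subset g(B)$.
\end{proof}

\subsection{Decomposition of the Plane}

The \emph{depth} of a point $z$ in a round annulus $A=\{a<|z-c|<b\}$ is
\[
x(z):=\min\Big\{\log\frac{|z-c|}{a},\ \log\frac{b}{|z-c|}\Big\}.
\]

\begin{lemma}\label{lem:dec}
There is a family $\mathcal A$ of at most $8dn$ disjoint annuli
$A=\{a<|z-c|<b\}$, with $0<a<b<\infty$, $c\in S$ and $A\cap S'=\emptyset$, with
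the following properties.
\begin{itemize}
\item[(a)] In each $A$ we have $\frac23|z-c|\le\delta(z)\le|z-c|$, and almost
everywhere
\[
\Big|\nabla\log\frac{|z-c|}{\delta(z)}\Big|\le\frac{e^{-x(z)}}{\delta(z)} .
\]
\item[(b)] For $X\ge1$, let $T_X$ be the set of points of $\bigcup_{k\le n}W_k$
that do not have depth at least $X$ in any $A\in\mathcal A$. Then
$\int_{T_X}\delta^{-2}\,dA\lesssim X\,dn$.
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in\C\setminus S$ choose a nearest point $c_z\in S$. Call $z$ \emph{thick}
if some $c'\in S$ satisfies $e^{-10}\le|c'-c_z|/\delta(z)\le e^{10}$. Then
$(z-c_z)/(c'-c_z)$ lies in a fixed compact subset of $\C\setminus\{0,1\}$. So the
hyperbolic density at $z$ of $\C\setminus\{c_z,c'\}$, and hence that of
$\C\setminus S$, is $\gtrsim1/\delta(z)$. The hyperbolic area of $\C\setminus S$
is $2\pi(\#S-1)$. Therefore the integral of $\delta^{-2}$ over the thick points
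is $\lesssim dn$.

Call a non-empty set $E\subset S$ a \emph{cluster} if
$100\diam E\le\dist(E,S\setminus E)$, the distance being infinite for $E=S$. Two
clusters that meet are nested, so there are fewer than $2\#S\le4dn$ clusters. For
each cluster choose $c\in E$ and put
\[
A_E:=\{3\diam E<|z-c|<\tfrac13\dist(E,S\setminus E)\}.
\]
These annuli are pairwise disjoint. For disjoint clusters, the discs bounded by
their outer circles are disjoint. If $E'\subsetneq E$, then
$\dist(E',S\setminus E')\le\diam E$, so $A_{E'}$ lies in the inner disc of $A_E$.
If $z$ is not thick, then $E=S\cap D(c_z,\delta(z))$ is a cluster and $z\in A_E$.

Cut the annuli $A_E$ along the concentric circles through the points of $S'$.
Truncate any piece of infinite modulus, keeping its intersection with
$\bigcup_kW_k$; this is possible by Lemma~\ref{lem:W}(a). Let $\mathcal A$ be the
resulting family.

For $z\in A\subset A_E$, a nearest point $c'$ of $S$ lies in $E$. So
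$|c'-c|\le a/3\le e^{-x(z)}|z-c|/3$, and (a) follows. In each $A$, the points of
depth less than $X$ have $|z-c|^{-2}dA$-measure at most $4\pi X$. This gives (b).
\end{proof}

\section{Estimates in Long Annuli}\label{sec:annuli}

In this section we fix $A\in\mathcal A$. After an affine change of coordinates,
$A=\{0<\log|z|<L\}$. For $k\le n$, the points $f^k(0)$ and $f^k(\infty)$ belong
to $S'$, so $f^{-k}(A)\subset\C\setminus\{0\}$.

Let $V$ be a component of $f^{-k}(A)$. Then $f^k:V\to A$ is a covering, of some
degree $\kappa$. On the strip $\Sigma=\{0<\re\zeta<L\}$ there is a holomorphic
map $g$ with
\[
f^k(g(\zeta))=e^\zeta ,
\]
which induces an isomorphism $\Sigma/2\pi i\kappa\Z\to V$. We write $x(\zeta)$
for the depth of $e^\zeta$, and put $h=g'/g$. At $z=g(\zeta)$ we have
\begin{equation}\label{eq:h}
\frac{z\,(f^k)'(z)}{f^k(z)}=\frac1{h(\zeta)} .
\end{equation}

\begin{lemma}\label{lem:cyl}
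\begin{itemize}
\item[(a)] $|h(\zeta)|\le4/\min\{\pi\kappa,x(\zeta)\}$.
\item[(b)] There are $h_0\in\{0,\frac1\kappa,-\frac1\kappa\}$ and $\gamma\in\C$
such that $\log g(\zeta)=h_0\zeta+\gamma+\xi(\zeta)$, where
\[
|\xi(\zeta)|\le100\,e^{-x(\zeta)/\kappa},\qquad
|\xi'(\zeta)|\le\frac{100}{\kappa}\,e^{-x(\zeta)/\kappa}
\]
whenever $x(\zeta)\ge5\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $g$ omits $0$ and is univalent on the disc of radius
$\min\{\pi\kappa,x(\zeta)\}$ about $\zeta$. So (a) follows from the one-quarter
theorem.

Expand $h(\zeta)=h_0+\sum_{j\ne0}c_je^{j\zeta/\kappa}$. The number $\kappa h_0$
is the winding number about $0$ of a simple closed curve, so it is $0$ or
$\pm1$. Suppose $x(\zeta)\ge5\kappa$. By (a), $|h|\le4/(\pi\kappa)$ on the two
lines of depth $\pi\kappa$. Hence
\[
|c_je^{j\zeta/\kappa}|\le\frac4{\pi\kappa}\,e^{-|j|(x(\zeta)/\kappa-\pi)} .
\]
Summing over $j\neq0$ gives (b), with
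$\xi(\zeta)=\sum_{j\ne0}\frac\kappa jc_je^{j\zeta/\kappa}$.
\end{proof}

For the rest of this section, fix $\Lambda\ge2$ and put $X=100\Lambda^2$. We show
that a deep near return with bounded derivative is almost a monomial.

\begin{lemma}\label{lem:mono}
Let $k\le n$, and let $z\in A\cap W_k$ satisfy $x(z)\ge X$ and
$|(f^k)'(z)|\le\Lambda$. Then there is a monomial $M(w)=bw^\sigma$, with
$\sigma\in\Z$ and $1\le|\sigma|\le2\Lambda$, such that
$|\log|M(z)/z||\le1$ and
\begin{equation}\label{eq:mono}
\Big|\log\frac{f^k(w)}{M(w)}\Big|\le300|\sigma|\,e^{-x(M(w))/|\sigma|}\le10^{-4}
\end{equation}
for all $w$ such that $M(w)$ has depth at least $X/2$ in $A$.
\end{lemma}

\begin{proof}
We have $|f^k(z)/z-1|<1/10$, so $f^k(z)\in A$. Let $V$ be the component of
$f^{-k}(A)$ containing $z$, and write $z=g(\zeta_0)$. Then
$x(\zeta_0)\ge X-1$, and $|h(\zeta_0)|\ge0.9/\Lambda$ by \eqref{eq:h}.
Lemma~\ref{lem:cyl}(a) now gives $\kappa\le2\Lambda$. At depth at least $X/2-1$
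we therefore have $x(\zeta)/\kappa\ge24\Lambda$, and Lemma~\ref{lem:cyl}(b)
applies. In particular $h_0\ne0$.

Put $\sigma=1/h_0$ and $M(w)=e^{-\sigma\gamma}w^\sigma$. Then
$M(g(\zeta))=e^{\zeta+\sigma\xi(\zeta)}$, and taking $\zeta=\zeta_0$ gives the
estimate for $M(z)$. Given $w$ as in the statement, let
$\zeta^*=\sigma(\log w-\gamma)$, so that $e^{\zeta^*}=M(w)$. By Rouch\'e's theorem
there is $\zeta\in D(\zeta^*,1)$ with $\zeta+\sigma\xi(\zeta)=\zeta^*$. Then
$g(\zeta)=w$ and $f^k(w)=M(w)e^{-\sigma\xi(\zeta)}$, which gives \eqref{eq:mono}.
\end{proof}

We call $\sigma$ the \emph{slope} of $f^k$ at $z$. Estimate \eqref{eq:mono} holds
in particular for $|\log(w/z)|\le1$. So Cauchy's estimates give
\begin{equation}\label{eq:slope}
\Big|\frac{w\,(f^k)'(w)}{f^k(w)}-\sigma\Big|\le10^{-3}
\qquad\text{for }|\log(w/z)|\le\tfrac12 .
\end{equation}
Thus the slope at a fixed point is the integer nearest to its multiplier. If
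$\sigma=1$, then $|f^k(w)-bw|\lesssim e^{-x(z)}|z|$ on $D(z,|z|/2)$, and hence
\begin{equation}\label{eq:flat}
\Big|(f^k)'(z)-\frac{f^k(z)}z\Big|\lesssim e^{-x(z)},\qquad
\sup_{D(z,|z|/4)}|(f^k)''|\lesssim\frac{e^{-x(z)}}{|z|}.
\end{equation}

The other slopes occur only near a few circles, whatever the values of $n$ and
$L$.

\begin{proposition}\label{prop:radii}
Let $Y_A$ be the set of $z\in A$ with $x(z)\ge2X$ such that, for some $k\le n$,
we have $z\in W_k$, $|(f^k)'(z)|\le\Lambda/2$, and the slope of $f^k$ at $z$ is
not $1$. Then $\int_{Y_A}|z|^{-2}dA\lesssim\Lambda^3$.
\end{proposition}

\begin{proof}
We may assume that $Y_A\ne\emptyset$, so $L\ge4X$. Take $z\in Y_A$, with
corresponding $k$ and slope $\sigma\neq1$. For $w=ze^\zeta$ with
$|\zeta|\le\frac12$, a branch of $\log(f^k(w)/w)$ differs from
$(\sigma-1)\zeta$ by less than $\frac18$, by \eqref{eq:mono}. Rouch\'e's theorem
gives a fixed point $p$ of $f^k$ with $|\log(p/z)|\le\frac12$. By
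\eqref{eq:slope}, it has $|(f^k)'(p)|\le\Lambda$ and slope $\sigma$.

Let $\Pi_\sigma$ be the set of values $\log|p|$ obtained in this way, as $z$ and
$k$ vary. We will prove that
\begin{equation}\label{eq:gap}
t_1,t_2\in\Pi_\sigma\cap[0,L/2],\quad|t_1-t_2|\le\frac L{100\sigma^2}
\quad\Longrightarrow\quad|t_1-t_2|\le1 .
\end{equation}
The same argument applies in $[L/2,L]$, with $\log|\cdot|$ replaced by
$L-\log|\cdot|$. It follows that $\Pi_\sigma$ is covered by $\lesssim\sigma^2$
intervals of length $1$. Summing over $|\sigma|\le2\Lambda$ proves the
proposition.

We use the following consequence of Lemma~\ref{lem:mono}. Let $p$ be a fixed
point of $f^k$ with $x(p)\ge X$, $|(f^k)'(p)|\le\Lambda$ and slope $\sigma$, and
suppose that $t=\log|p|\le0.55L$. Then
\begin{equation}\label{eq:affine}
u:=\sigma(\log|w|-t)\in[0,L/10]\quad\Longrightarrow\quad
\big|\log|f^k(w)|-t-u\big|\le10^{-3}.
\end{equation}
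Indeed, $\log|M(p)|$ is within $10^{-4}$ of $t$. So $\log|M(w)|$ is within
$10^{-4}$ of $t+u$, and $M(w)$ has depth at least $X/2$.

Now let $t_i=\log|p_i|$ be as in \eqref{eq:gap}, with $f^{k_i}(p_i)=p_i$. Label
the points so that $u=\sigma(t_1-t_2)\ge0$. Put $q=f^{k_2}(p_1)$ and
$t'=\log|q|$. Applying \eqref{eq:affine} to $p_2$, with $w=p_1$, gives
\begin{equation}\label{eq:tprime}
|t'-t_1-(\sigma-1)(t_1-t_2)|\le10^{-3}.
\end{equation}
It follows that $x(q)\ge X$, $t'\le0.55L$ and $|\sigma(t'-t_1)|\le L/10$.

The point $q$ lies on the cycle of $p_1$. So it is a fixed point of $f^{k_1}$
with the same multiplier, and hence the same slope. We may therefore apply
\eqref{eq:affine} with $k=k_1$, taking one of $p_1,q$ as $p$ and the other as
$w$. Since $w$ is fixed, we obtain $|\sigma-1|\,|t'-t_1|\le10^{-3}$. Together
with \eqref{eq:tprime} and $|\sigma-1|\ge1$, this proves \eqref{eq:gap}.
\end{proof}

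\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

There are at most $2d-2$ cycles with $|\lambda|<\frac12$. For $n/2<m\le n$, let
$N_m$ be the number of \emph{points} of period $m$ with
$\frac12\le|\lambda|\le R$. Each of the cycles concerned has more than $n/2$
points, so the first assertion of the theorem follows from
\begin{equation}\label{eq:goal}
\sum_{n/2<m\le n}N_m\lesssim R^9\,dn .
\end{equation}
The second assertion follows by summing over dyadic ranges.

{\bf Choice of constants:}
Let $K$ be as in Lemma~\ref{lem:W}(b). By Lemma~\ref{lem:W}(c), there is an
absolute constant $K_1\ge1$ such that, if $y\in W_k$ and
$|(f^k)'(y)|\le2K^2R$, then
\begin{equation}\label{eq:K1}
|(f^k)'|\le K_1R\quad\text{on }D\big(y,\delta(y)/(K_1R)\big).
\end{equation}
Put
\[
\eps:=\frac1{10K_1R},\qquad\Lambda:=2KK_1R,\qquad X:=100\Lambda^2 .
\]
Let $W_k^*$ be the union of the components of $W_k$ that contain a point where
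$|(f^k)'|\le K_1R$. Then $|(f^k)'|\le\Lambda/2$ on $W_k^*$. Let
$\Omega_m\subset W_m^*$ be the union of the components of $W_m$ that contain a
point counted by $N_m$. Then
\begin{equation}\label{eq:Omega}
\frac1{2K}\le|(f^m)'|\le KR\qquad\text{on }\Omega_m .
\end{equation}

{\bf The closest return function:}
For $z\in\Omega_m$ define
\[
U_m(z):=\max\Big\{\frac{20\,|G_m(z)|}{\delta(z)},\ \
\max_{k<m:\ z\in W_k^*}\Big|\frac{G_m}{G_k}(z)\Big|\Big\}\in[0,\infty],
\]
where $G_m/G_k$ is regarded as a meromorphic function.

Suppose that $z_0\in\Omega_m\setminus W_k^*$. Then $z_0$ has a neighbourhood
which is either disjoint from $W_k^*$, or on which $|G_k|>\delta/20$. In both
cases the $k$-th quotient does not affect $U_m$ near $z_0$. So locally $U_m$ is
the maximum of a fixed finite list of terms, and in particular it is continuous.

The function $-\log\delta=\max_{c\in S}(-\log|\cdot-c|)$ is subharmonic on
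$\C\setminus S$. Hence, on the open set $\{U_m<\infty\}$, the function $U_m$ is
locally Lipschitz and $\log U_m$ is subharmonic. At a point $p$ of period $m$, no
$G_k$ with $k<m$ vanishes. So $\log U_m-\log|G_m|$ is subharmonic near $p$, and
the positive measure $\Delta\log U_m$ has an atom of mass at least $2\pi$ at $p$.
Finally, the first term in $U_m$ tends to $2$ at $\partial\Omega_m$, so
$\{U_m\le1\}$ is a compact subset of $\Omega_m$.

{\bf Counting by flux:}
Let $\chi$ be the continuous function that equals $1$ on $[0,\eps/2]$, equals $0$
on $[\eps,\infty]$, and is affine in between. Put
\[
E_m:=\{z\in\Omega_m:\ \eps/2<U_m(z)<\eps\}.
\]
The function $\chi(U_m)$ is Lipschitz, with compact support in $\{U_m<1\}$, and
$\log U_m$ is Lipschitz near the support of its gradient. So we may integrate by
parts:
\begin{equation}\label{eq:flux}
2\pi N_m\le\int\chi(U_m)\,\Delta\log U_m
=\frac2\eps\int_{E_m}\frac{|\nabla U_m|^2}{U_m}\,dA
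\le\frac4{\eps^2}\int_{E_m}|\nabla U_m|^2\,dA .
\end{equation}

{\bf The sets $E_m$ are disjoint, apart from finitely many points:}
Let $n/2<m<m'\le n$, and suppose that $z\in E_m\cap E_{m'}$ is not periodic with
period at most $n$. Put $a=G_m(z)\neq0$ and $a'=G_{m'}(z)$. The inequality
$U_m(z)<\eps$ gives $|a|<\eps\delta(z)/20$. Since $z\in W_m^*$, the inequality
$U_{m'}(z)<\eps$ gives $|a'|<|a|$.

Let $k=m'-m$, and note that $k<m$. At the point $y=f^m(z)=z+a$ we have
$|G_k(y)|=|a'-a|\le2|a|$, so $y\in W_k$. By \eqref{eq:Omega},
\[
|(f^k)'(y)|=\frac{|(f^{m'})'(z)|}{|(f^m)'(z)|}\le2K^2R .
\]
The disc in \eqref{eq:K1} contains $z$. Therefore $|(f^k)'(z)|\le K_1R$ and
\[
|G_k(z)|\le|G_k(y)|+(K_1R+1)|a|\le3K_1R\,|a|<\delta(z)/10 .
\]
Thus $z\in W_k^*$. But then $U_m(z)\ge|a|/|G_k(z)|\ge1/(3K_1R)>\eps$, a
contradiction.

{\bf The gradient of $U_m$:}
Almost everywhere on $E_m$, the gradient of $U_m$ is the gradient of a term
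attaining the maximum. We claim that
\begin{equation}\label{eq:grad}
|\nabla U_m|\lesssim R^2/\delta\qquad\text{a.e.\ on }E_m .
\end{equation}
For the first term this follows from \eqref{eq:Omega}. Suppose that the maximum
at $z$ is attained by $|\rho|$, where $\rho=G_m/G_k$. Put $a=G_m(z)$ and
$b=G_k(z)$. We may assume $a\ne0$, and then $|a|\le|b|\le\delta(z)/20$. We have
\[
\rho'(z)=\frac{G_m'(z)\,b-G_k'(z)\,a}{b^2}.
\]
The iterates commute, so $f^m(z+b)=f^k(z+a)$. Expand both sides at $z$. If
$|(f^m)''|$ and $|(f^k)''|$ are at most $B$ on the closed disc of radius $|b|$
about $z$, we find $|G_m'(z)b-G_k'(z)a|\le B|b|^2$. That is,
\begin{equation}\label{eq:commute}
|\rho'(z)|\le B .
\end{equation}
If $|b|<\delta(z)/(10\Lambda)$, then Lemma~\ref{lem:W}(c) allows
$B\lesssim\Lambda^2/\delta(z)$. Otherwise we have directly
$|\rho'(z)|\le(\Lambda+2)/|b|\lesssim\Lambda^2/\delta(z)$. This proves
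\eqref{eq:grad}.

There is a better bound deep inside an annulus $A\in\mathcal A$, which we
normalise as in Section~\ref{sec:annuli}. Let $z\in E_m\cap A$, with
$x(z)\ge2X$ and $z\notin Y_A$. Then $f^m$ has slope $1$ at $z$, and so does every
$f^k$ with $z\in W_k^*$. We claim that, at almost every such point,
\begin{equation}\label{eq:graddeep}
|\nabla U_m(z)|\lesssim e^{-x(z)}/\delta(z).
\end{equation}
For a quotient, this follows from \eqref{eq:commute} and the second part of
\eqref{eq:flat}, because $|b|\le|z|/20$. The first term equals
$20\,|f^m(z)/z-1|\cdot|z|/\delta(z)$. For it, the claim follows from the first
part of \eqref{eq:flat} and Lemma~\ref{lem:dec}(a).

{\bf Summation:}
Let $Y=\bigcup_{A\in\mathcal A}Y_A$. We sum \eqref{eq:flux} over $m$ and use the
disjointness of the sets $E_m$. We apply \eqref{eq:grad} on $T_{2X}\cup Y$, and
\eqref{eq:graddeep} elsewhere. By Lemma~\ref{lem:dec} and
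Proposition~\ref{prop:radii},
\begin{align*}
\sum_mN_m&\lesssim R^2\Big(R^4\int_{T_{2X}\cup Y}\frac{dA}{\delta^2}
+\sum_{A\in\mathcal A}\int_A e^{-2x}\,\frac{dA}{\delta^2}\Big)\\
&\lesssim R^2\big(R^4(X+\Lambda^3)+1\big)\,dn\ \lesssim\ R^9\,dn .
\end{align*}
This is \eqref{eq:goal}, and the proof is complete.\qed

\begin{proof}[Proof of Corollary~\ref{cor:most}]
Apply Theorem~\ref{thm:main} to the periods in $(2^{j-1},2^j]$, with
$R=2\cdot2^{j/10}$. This range contains $\lesssim d\,2^{9j/10}$ exceptional
periods. Now sum over $j\le\log_22n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
The spherical derivative is a Lipschitz function and equals $1$ at $z_0$. So a
small cycle of period $m$ has $|\lambda|\le(1+C_f/m)^m\le e^{C_f}$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\section{Cycles of a Single Period}\label{sec:single}

In this section we prove Theorem~\ref{thm:single}. By Theorem~\ref{thm:main},
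there are $\lesssim d$ cycles of period $n$ with $|\lambda|\le1000$. So it
suffices to show that $F=f^n$ has $\lesssim dn\,R^2\log^2R$ fixed points $p$ with
$1000\le|F'(p)|\le R$. Only such points are considered below. Put
\[
\ell:=2\log(1000R),\qquad X:=200\,\ell ,
\]
so that $100e^{-\ell/2}=1/(10R)$.

{\bf Points in $T_X$:}
By Lemma~\ref{lem:W}(c), the disc $D(p,c\,\delta(p)/R)$ lies in $W_n$, for a small
absolute constant $c$. These discs are pairwise disjoint by
Lemma~\ref{lem:W}(d). Each has $\delta^{-2}dA$-measure $\gtrsim R^{-2}$, and lies
in $T_{X+1}$ if $p\in T_X$. By Lemma~\ref{lem:dec}(b), there are
$\lesssim R^2\ell\,dn$ such points.

It remains to show that each $A\in\mathcal A$ contains $\lesssim R^2\log^2R$
points $p$ of depth at least $X$. We use the notation introduced before
Lemma~\ref{lem:cyl}, for the component $V$ of $F^{-1}(A)$ containing $p$. Write
$p=g(\zeta_p)$. Then $x(\zeta_p)=x(p)$ and $1/R\le|h(\zeta_p)|\le1/1000$. The
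fixed points in $V$ correspond to the solutions of
\[
H(\zeta):=\zeta-\log g(\zeta)\in2\pi i\Z ,
\]
taken modulo $2\pi i\kappa$. Note that $H$ is injective on any convex set on
which $|h|\le\frac12$.

{\bf Points with $x(p)\ge\ell\kappa$:}
By Lemma~\ref{lem:cyl}(b), $|h-h_0|\le1/(10R\kappa)$ at depth at least
$\ell\kappa/2$. Evaluating at $\zeta_p$ shows that $h_0=\pm1/\kappa$ and
$900\le\kappa\le2R$. So $H$ is injective on $\{x\ge\ell\kappa\}$. It satisfies
$H(\zeta+2\pi i\kappa)=H(\zeta)+2\pi i(\kappa\mp1)$. Hence $V$ contains at most
$\kappa+1$ points of this kind.

Since $L\ge2\ell\kappa$, we have $|h|\ge1/(2\kappa)$ on $\{x\ge L/4\}$. The image
of this strip under $g$ therefore has $|z|^{-2}dA$-measure at least
$\pi L/(4\kappa)$. By Lemma~\ref{lem:cyl}(b), on this image $\log|z|$ differs from
$\log|p|$ by at most $L/\kappa+1\le2L$. So the image lies in
$\{-2L<\log|z|<3L\}$, which has measure $10\pi L$. Distinct components are
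disjoint, so $\sum_V1/\kappa\le40$, the sum being over the components that
contain a point of this kind. Consequently $\sum_V(\kappa+1)\lesssim R^2$.

{\bf Points with $x(p)<\ell\kappa$:}
Put $r_p=x(p)/(2\ell)$, so that $100\le r_p<\kappa/2$. The function $\log g$ is
univalent on $D(\zeta_p,2r_p)$. By Koebe's theorem and Lemma~\ref{lem:cyl}(a),
\[
\frac1{81R}\le|h|\le\frac4{r_p}\qquad\text{on }D(\zeta_p,r_p).
\]
Taking $\zeta=\zeta_p$ gives $r_p\le4R$, so $x(p)\le8\ell R$. On $D(\zeta_p,r_p)$
the function $H$ is injective and $|H'|\le2$. So this disc accounts for
$\lesssim r_p$ fixed points.

In each cylinder $\Sigma/2\pi i\kappa\Z$, use Vitali's lemma to select disjoint
discs $D_p=D(\zeta_p,r_p/5)$ such that the discs $D(\zeta_p,r_p)$ cover all the
points under consideration. The sets $g(D_p)$ are pairwise disjoint, also for
different components $V$. Each has $|z|^{-2}dA$-measure $\gtrsim r_p^2/R^2$, and
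on it the depth differs from $x(p)=2\ell r_p$ by at most $1$. Hence the number of
points is
\[
\lesssim\sum_pr_p\lesssim R^2\ell\sum_p\int_{g(D_p)}\frac{dA}{x(z)\,|z|^2}
\lesssim R^2\ell\int_1^{8\ell R+1}\frac{dx}x\lesssim R^2\log^2R ,
\]
where the sums run over the selected discs. This proves
Theorem~\ref{thm:single}.\qed

\section{Necessity of the Bounds}\label{sec:examples}

{\bf Example 1:}
The polynomial $z\mapsto(dz-z^d)/(d-1)$ fixes each of its $d-1$ finite critical
points. So the dependence on $d$ in Theorems~\ref{thm:main} and
\ref{thm:single} cannot be better than linear.

{\bf Example 2:}
The Feigenbaum quadratic polynomial has a real cycle of period $2^j$ for every
$j\ge0$. By the real bounds for its renormalisations \cite[Chapter VI]{MS}, the
multipliers of these cycles are bounded. So, for a fixed $R$, there are at least
$\log_2n$ cycles with period at most $n$ and $|\lambda|\le R$. The logarithm in
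Theorem~\ref{thm:main} is therefore necessary.

{\bf Example 3:}
Let $f$ be the Latt\`es map of degree $4$ induced by multiplication by $2$ on a
torus. It has asymptotically $4^n/n$ cycles of period $n$, and for $n\ge2$ they
have $|\lambda|=2^n$. With $R=2^n$, their number is asymptotic to $R^2/\log_2R$.
So the exponent $2$ in Theorem~\ref{thm:single} is optimal.

{\bf Example 4:}
Let $f(z)=z^2+\frac14$, and take a small disc $D$ centred at a point of $J$ in a
repelling petal of $\frac12$. The $j$-th iterate of the local inverse of $f$ takes
$D$ towards $\frac12$, with derivative comparable to $j^{-2}$. Compose it with a
fixed inverse branch taking a neighbourhood of $\frac12$ well inside $D$. This
produces, for each large $n$, a cycle of period $n$ with $|\lambda|$ comparable to
$n^2$. So the lower bound in Corollary~\ref{cor:most} cannot be better than a
power of the period.

\section{Partition Functions}\label{sec:Z}

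In this section we prove Theorem~\ref{thm:Z}. The normalisations of
Section~\ref{subsec:norm} are no longer in force. Distances, derivatives and the
discs $B(z,r)$ are spherical, and constants may depend on $f$, $\phi$ and $t$.
The pressure $P(\psi)$ is finite, because invariant measures on $J$ have
non-negative Lyapunov exponent \cite{Prz93}. We divide the fixed points of $f^n$
in $J$ into polynomially many groups. Each group is either a single point or
generates a horseshoe, whose pressure is estimated in the standard way, cf.\
\cite{PU}.

Fix a finite set $Q$ with $f(Q)\subset Q$ and $\#Q\ge3$. Let $S_n$ be the union of
$Q$ and the critical values of $f^n$, so that $\#S_n=O(n)$. Let
$\delta(z)=\dist(z,S_n)$. For $j\le n$, every inverse branch $g$ of $f^j$ on
$B(z,\delta(z))$ omits $Q$. By the theorems of Montel and Koebe, there is
$\theta_0>0$ such that, for $\theta\le\theta_0$,
\begin{equation}\label{eq:branch}
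\diam g(B)=O(\theta)\quad\text{and}\quad\sup_B|g'|\le2\inf_B|g'|,
\qquad\text{where }B=B(z,\theta\delta(z)).
\end{equation}

{\bf Single points:}
The invariant measure on the cycle of $p$ shows that
$e^{\psi_n(p)}\le e^{nP(\psi)}$. We use this bound for two sets of points.

The first consists of the fixed points of $f^n$ in $J$ with $|(f^n)'(p)|\le16$.
Cycles in $J$ have $|\lambda|\ge1$, so these points lie on cycles with period at
most $n$ and $|\lambda|\le16$. By Theorem~\ref{thm:main}, summed over dyadic
ranges, there are $O(n)$ such points.

For the second set, let $\Gamma=\max\{2,\sup|f'|\}$ and suppose that
$|(f^n)'(p)|>16$. Rotate the sphere so that $p=0$. Then $f^n$ maps a disc about
$0$ of radius comparable to $\Gamma^{-n}$ into the unit disc. On the disc of half
that radius, $f^n$ differs from its linear part at $0$ by $O(\Gamma^{2n}|z|^2)$.
So there is $c>0$ such that no other fixed point lies within $2c\,\Gamma^{-2n}$ of
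$p$. It follows that at most $\#S_n=O(n)$ of these points have
$\delta(p)<c\,\Gamma^{-2n}$. They form the second set.

{\bf Horseshoes:}
The set $\{\delta\ge c\,\Gamma^{-2n}\}$ is covered by $O(\theta^{-2}n^2)$ discs of
the form $B(z,\theta\delta(z)/2)$. Indeed, $O(\theta^{-2})$ discs suffice for
each choice of a nearest point in $S_n$ and a dyadic value of $\delta$. Let $\Pi$
be the set of remaining fixed points in one of these discs, and suppose that it
is non-empty. Let $B=B(z,\theta\delta(z))$, and for $p\in\Pi$ let $g_p$ be the
inverse branch of $f^n$ on $B(z,\delta(z))$ that fixes $p$.

By \eqref{eq:branch}, $|g_p'|\le\frac18$ on $B$, so $g_p(B)$ is relatively compact
in $B$. A contraction has only one fixed point, so the branches $g_p$ are
distinct, and hence have disjoint images. Their limit set is contained in $J$,
and $f^n$ acts on it as the full shift on $\Pi$. Each $f^j\circ g_p$ with
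$j\le n$ is again an inverse branch. So \eqref{eq:branch} gives
\[
|\psi_n(y)-\psi_n(p)|\le Cn\theta^\alpha+|t|\log2\qquad\text{for }y\in g_p(B)\cap J .
\]
Let $\nu$ be the Bernoulli measure on the limit set with weights proportional to
$e^{\psi_n(p)}$. The measure $\frac1n\sum_{j<n}f^j_*\nu$ is $f$-invariant and has
entropy $h_\nu(f^n)/n$. Therefore
\[
nP(\psi)\ge h_\nu(f^n)+\int\psi_n\,d\nu
\ge\log\sum_{p\in\Pi}e^{\psi_n(p)}-Cn\theta^\alpha-|t|\log2 .
\]
Adding up all the groups, we obtain
\[
Z_n(\psi)\le C\,\theta^{-2}n^2\,e^{Cn\theta^\alpha}\,e^{nP(\psi)} .
\]
Take $\theta=\theta_0n^{-1/\alpha}$. If $\phi$ is constant, the factor
$e^{Cn\theta^\alpha}$ is absent, and we take $\theta=\theta_0$ instead. This
proves Theorem~\ref{thm:Z}.\qed

\end{document}
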